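\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Jerison's conjecture on the Hessian of log-concave ground states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\small
\parbox{0.85\textwidth}{
\textbf{Abstract.} Let $u$ be the first Dirichlet eigenfunction of a convex domain in $\R^n$. Jerison conjectured that the Hessian of $-\log u$ satisfies a Harnack inequality on the set where $u$ is at least half its maximum. We prove that the conjecture is true in the plane and false in every dimension $n\ge6$. One half of it, a lower bound for the Hessian of the optimal order in every direction, holds in all dimensions. The proofs use the second-order score, studied by Toscani for log-concave densities, and the Dirichlet heat semigroup.

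\medskip
\textbf{Keywords.} Ground state, log-concavity, second-order score, Harnack inequality.}
\end{center}

\medskip

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded convex domain, and let $u$ be its ground state, that is, the positive solution of
\begin{equation}\label{eig}
-\Delta u=\lambda u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,\qquad \max u=1 .
\end{equation}
Write $u=e^{-\Phi}$, and consider the matrix
\begin{equation}\label{hess}
\cH(x)=\nabla^2\Phi(x)=\frac{\nabla u\otimes\nabla u}{u^2}-\frac{\nabla^2u}{u}.
\end{equation}
By a theorem of Brascamp and Lieb \cite{BL}, $\cH$ is positive semi-definite. If $u$ were a Gaussian function, $\cH$ would be constant. Jerison \cite{J1} (see also \cite{J2}) conjectured that this remains true up to bounded factors on the set $K=\{u\ge1/2\}$. In other words, the Harnack inequality
\begin{equation}\label{conj}
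\cH(x)\le C_n\,\cH(y),\qquad x,y\in K,
\end{equation}
should hold in the sense of quadratic forms, with a constant depending only on the dimension. The difficulty lies in the uniformity with respect to $\Omega$. The set $K$ may have $n$ widely different lengths, and classical elliptic estimates see only the shortest one.

Let $\ell_1\ge\dots\ge\ell_n$ be the semi-axes of the John ellipsoid of $K$. Take the coordinate axes parallel to them, and set
\[
Q=\operatorname{diag}(\ell_1^{-2},\dots,\ell_n^{-2}).
\]
Our first result is that, in every dimension,
\begin{equation}\label{weak}
\frac1{C_n|K|}\int_K\cH(y)\,dy\ \le\ Q\ \le\ C_n\,\cH(x),\qquad x\in K .
\end{equation}
Thus $\cH$ satisfies a weak Harnack inequality, in which the supremum is replaced by the average. Moreover, \eqref{conj} is equivalent to the pointwise upper bound
\begin{equation}\label{upper}
\cH(x)\le C_n\,Q,\qquad x\in K .
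\end{equation}
We prove \eqref{upper} for $n=2$, so that the conjecture holds in the plane. On the other hand, for each $n\ge6$ we construct centrally symmetric convex domains for which
\begin{equation}\label{fail}
\sup_{x,y\in K}\ \frac{\partial_{11}\Phi(x)}{\partial_{11}\Phi(y)}
\end{equation}
is arbitrarily large. Hence the conjecture is false, and it stays false if $1/2$ is replaced by any level smaller than $1$. We do not decide whether \eqref{upper} holds for $n=3,4,5$.

The closest earlier results concern the plane. There, Grieser and Jerison \cite{GJ} described $u$ by means of an ordinary differential equation. Beck \cite{Be1} then obtained second derivative estimates of the sharp order on a superlevel set near the maximum, and showed that the shape of the level sets stabilizes there. In higher dimensions, Beck \cite{Be2} estimated the size of the region in which $u$ is concentrated. Andrews and Clutterbuck \cite{AC} proved a sharp modulus of concavity for $\log u$, which gives
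\[
\cH\ge\frac{\pi^2}{(\operatorname{diam}\Omega)^2}\,I_n .
\]
This bound is the same in all directions, and $\operatorname{diam}\Omega$ can be much larger than $\ell_1$. The constant rank theorem \cite{KL} and its quantitative version \cite{SW} give information on the eigenvalues of $\cH$, but only locally. Fisher information was recently used in \cite{CS} to bound the eigenvalue $\lambda$, whereas the present question is a pointwise one.

Our method has a parallel in a paper of Toscani \cite{Tos} on the entropy power inequality. He extended Blachman's argument \cite{Bla} from the score of a convolution to the matrix \eqref{hess}, which he called the second-order score, and he used the sign given by log-concavity to control its square. Since $u$ is an eigenfunction of a heat semigroup, here an analogous computation gives the stationary identity
\begin{equation}\label{ric0}
\Delta\cH-2\,\nabla\Phi\cdot\nabla\cH=2\cH^2 .
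\end{equation}
The sign of $\cH$ enters in two ways. It allows us to integrate a finite difference form of \eqref{ric0} along the semigroup, with no information at the boundary, and this leads to \eqref{weak}. It also gives $0\le\cH^2\le(\tr\cH)\,\cH$, which turns \eqref{ric0} into linear inequalities for the diagonal entries. These are used both in the plane and in the counterexample.

Section \ref{sec2} contains the proof of \eqref{weak}. The bound \eqref{upper} is studied in Section \ref{sec3}, first in the plane and then in dimension $n\ge6$.

\section{A new inequality for ground states}\label{sec2}

\subsection{Log-concave functions and second-order scores}

We use the following results of \cite[Section 6]{BL}. Let $D$ be a bounded convex domain. The Dirichlet heat semigroup of $D$ maps log-concave functions to log-concave functions. If $V$ is convex and Lipschitz on $D$, the Dirichlet ground state of $-\Delta+V$ is log-concave. We also use Pr\'ekopa's theorem that marginals of log-concave functions are log-concave.

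For a smooth positive density $f$, write $\cH_f=-\nabla^2\log f$. Let $S$ be the sum of two independent vectors with densities $f$ and $g$, and let $a+b=1$. The matrix inequality of \cite{Tos} is obtained by discarding the last term in
\[
\cH_{f*g}(S)=\E\big[a^2\cH_f+b^2\cH_g\,\big|\,S\big]-\operatorname{Cov}\big(a\nabla\log f+b\nabla\log g\,\big|\,S\big).
\]
When $a=1$ and $g$ is the heat kernel at a small time $t$, this covariance is $2t\cH_f^2$ to first order. We shall keep this term. For a ground state $e^{-\Phi}$ of $-\Delta+V$, with eigenvalue $\lambda$, it can be found directly. One has
\begin{equation}\label{hj}
\Delta\Phi=|\nabla\Phi|^2+\lambda-V,
\end{equation}
and two differentiations give, wherever $V$ is smooth,
\begin{equation}\label{ric}
\cL\cH=2\cH^2-\nabla^2V,\qquad \cL=\Delta-2\,\nabla\Phi\cdot\nabla .
\end{equation}
Until Subsection \ref{sec32} we take $V=0$.

Let us fix the notation. We put the origin at a maximum point of $u$, and set $K_B=\{\Phi\le B\}$ for $B>0$. These are compact convex subsets of $\Omega$, and $K=K_{\log2}$. By convexity,
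\begin{equation}\label{nest}
K_B\subset K_{B'}\subset (B'/B)\,K_B,\qquad 0<B\le B'.
\end{equation}
We fix a level $A>0$. The letters $c,C$ denote positive constants that depend only on $n$ and $A$.

Let $|x|_Q^2=\sum_j x_j^2/\ell_j^2$ and $\cE=\{|x|_Q\le1\}$. By John's theorem, $z+\cE\subset K\subset z+n\cE$ for some $z$. As $0\in K$, this gives $K\subset2n\cE$, and then \eqref{nest} yields
\begin{equation}\label{growth}
|x|_Q\le C\,(1+\Phi(x)),\qquad x\in\Omega .
\end{equation}
Consequently
\begin{equation}\label{mass}
\int_\Omega(1+\Phi)\,u\,dx\le C|K|,\qquad \frac{|K|}4\le\int_\Omega u^2\,dx\le C|K| .
\end{equation}

\subsection{An inequality along the heat semigroup}

Let $T_t$ be the Dirichlet heat semigroup of $\Omega$, and define
\[
P_t\phi=e^{\lambda t}\,u^{-1}\,T_t(u\phi).
\]
This is a Markov semigroup with generator $\cL$. It is symmetric with respect to the probability measure $\nu$ with density proportional to $u^2$, and its Dirichlet form is $\int|\nabla\phi|^2\,d\nu$. The associated process solves
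\begin{equation}\label{sde}
dX_t=-2\nabla\Phi(X_t)\,dt+\sqrt2\,dB_t .
\end{equation}
It never leaves $\Omega$, because $P_t1=1$.

Let $X$ and $X'$ solve \eqref{sde} with the same Brownian motion, starting from $x$ and $x'$. Their difference $D_t=X_t'-X_t$ is differentiable in $t$, and $|D_t|$ is non-increasing since $\Phi$ is convex. Consider the second difference
\[
\cC(x,x')=\Phi(x)+\Phi(x')-2\Phi\Big(\frac{x+x'}2\Big)\ge0 ,
\]
which is the concavity function of Korevaar \cite{Kor}. Denote by $\xi,\xi',\eta$ the values of $\nabla\Phi$ at $X_t$, at $X_t'$ and at their midpoint. By It\^o's formula and \eqref{hj}, the drift of $\cC(X_t,X_t')$ is
\[
|\xi|^2+|\xi'|^2-2|\eta|^2-2\xi\cdot(\xi-\eta)-2\xi'\cdot(\xi'-\eta)=-|\xi-\eta|^2-|\xi'-\eta|^2 .
\]
This is the finite difference form of \eqref{ric0}. The right-hand side is at most $-\frac12|\xi-\xi'|^2=-\frac18|\dot D_t|^2$. Log-concavity makes $\cC$ non-negative, and a non-negative local martingale is a supermartingale. Therefore
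\begin{equation}\label{energy}
\E\int_0^\infty|\dot D_t|^2\,dt\le8\,\cC(x,x').
\end{equation}
One may view \eqref{energy} as the remainder in Borell's stochastic proof of concavity \cite{Bor}.

Now take $x'=x+hv$ and let $h\to0$. Then $\cC(x,x')=\frac14h^2\,v\cdot\cH(x)v+o(h^2)$, so \eqref{energy} and the Cauchy--Schwarz inequality give
\[
\E|D_t-hv|^2\le2t\,h^2\,v\cdot\cH(x)v+o(h^2).
\]
If $\phi\in C^2(\R^n)$ has bounded derivatives, then $\phi(X_t')-\phi(X_t)=\nabla\phi(X_t)\cdot D_t+O(h^2)$. We take expectations and divide by $h$. Since $P_t\phi$ is smooth in $\Omega$, we obtain
\begin{equation}\label{comm}
\big|\partial_vP_t\phi(x)-P_t(\partial_v\phi)(x)\big|\le\|\nabla\phi\|_\infty\sqrt{2t\;v\cdot\cH(x)v}.
\end{equation}
Thus a small second-order score forces the semigroup to commute approximately with differentiation.

We need two more properties of $P_t$. The first is standard. In the coupling by reflection \cite{LR}, the convexity of $\Phi$ shows that, until the two processes meet, their distance is at most $|x-x'|+2\sqrt2\,\beta_t$, where $\beta$ is a standard Brownian motion. (See \cite{GLL} for this coupling in the case of ground states.) The probability that they have not met by time $t$ is then at most $|x-x'|/(2\sqrt{\pi t})$. Hence
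\begin{equation}\label{refl}
|\nabla P_t\phi|\le t^{-1/2}\qquad\text{if }0\le\phi\le1 .
\end{equation}

For the second, consider $F=u^2P_t(1/u)=e^{\lambda t}\,u\,T_t1$. This function is log-concave. It satisfies $F\ge u^2$, and $\int F=\int u\le C|K|$ by the symmetry of $T_t$. For $x\in\Omega$ and $y\in K$ we have $F(\frac{x+y}2)\ge\frac12F(x)^{1/2}$. Integrating over $y\in K$, we find $F(x)\le C$. In other words, for the process started at $x$,
\begin{equation}\label{tight}
\E\,e^{\Phi(X_t)}\le C\,e^{2\Phi(x)}\qquad\text{for all }t>0 .
\end{equation}

\subsection{The first-order score}

For a general log-concave function, the level sets $K_A$ and $K_{A+1}$ may nearly touch. We now show that this does not happen for a ground state.

Fix $k\le n$ and a unit vector $\theta\in\operatorname{span}(e_1,\dots,e_k)$. Let $X'$ be the stationary solution of \eqref{sde}, with $X_0'$ distributed according to $\nu$ and independent of $B$, and put $Y_t'=\theta\cdot(X_t'-X_0')$. By reversibility, $Y_t'$ is a symmetric random variable. We claim that
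\begin{equation}\label{incr}
\E\,(Y_t')^2\ge ct,\qquad 0<t\le\ell_k^2 .
\end{equation}
Indeed, let $f(x)=\theta\cdot x$, so that $\E(Y_t')^2=2\langle f,f-P_tf\rangle$ in $L^2(\nu)$. By the spectral theorem, both $\|f-P_tf\|^2$ and $t\|\nabla P_tf\|^2$ are at most $\langle f,f-P_tf\rangle$. Rescaling a fixed bump function, we get a smooth $\chi$ supported in $z+\cE\subset K$, with
\[
0\le\chi\le1,\qquad \int\chi\,dx\ge c|K|,\qquad |\partial_\theta\chi|\le C/\ell_k .
\]
Since $\partial_\theta f=1$,
\[
\int\chi\,dx=\int\chi\,\partial_\theta P_tf\,dx-\int(f-P_tf)\,\partial_\theta\chi\,dx .
\]
By \eqref{mass}, $dx\le C|K|\,d\nu$ on $K$. It follows that
\[
c\le\big(t^{-1/2}+\ell_k^{-1}\big)\,\langle f,f-P_tf\rangle^{1/2},
\]
which proves \eqref{incr}.

Suppose now that $x\in K_A$ and that $\xi=\nabla\Phi(x)$ is a non-zero vector of $\operatorname{span}(e_1,\dots,e_k)$. Take $\theta=\xi/|\xi|$. Let $X$ start from $x$ and be driven by the same Brownian motion as $X'$, and put $Y_t=\theta\cdot(X_t-x)$. Convexity gives $|\xi|\,Y_t\le\Phi(X_t)$, and so, by \eqref{tight},
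\[
\E\,(Y_t)_+^2\le C/|\xi|^2 .
\]
On the other hand, $\E(Y_t')_+^2\ge ct$ for $t\le\ell_k^2$, by \eqref{incr} and symmetry. Since $|Y_t'-Y_t|\le|D_t-D_0|$, we conclude that
\[
\E|D_t-D_0|^2\ge ct\qquad\text{for }t_0\le t\le\ell_k^2,\qquad t_0=C/|\xi|^2 .
\]
If $t_0<\ell_k^2$, then Hardy's inequality, \eqref{energy} and \eqref{mass} give
\[
c\log\frac{\ell_k^2}{t_0}\le\E\int_0^\infty\frac{|D_t-D_0|^2}{t^2}\,dt\le4\,\E\int_0^\infty|\dot D_t|^2\,dt\le32\Big(A+\int\Phi\,d\nu\Big)\le C .
\]
In either case $\ell_k^2\le Ct_0$. We have shown that
\begin{equation}\label{wall}
x\in K_A,\quad\nabla\Phi(x)\in\operatorname{span}(e_1,\dots,e_k)\quad\Longrightarrow\quad|\nabla\Phi(x)|\le C/\ell_k .
\end{equation}

To remove the restriction on the gradient, let $\Phi_k(y)$, $y\in\R^k$, be the minimum of $\Phi(y,y')$ over $y'\in\R^{n-k}$. This function is convex and has compact sublevel sets. If the minimum is attained at $y'$, then $\Phi_k\le\Phi(\cdot,y')$ with equality at $y$. Hence $\Phi_k$ is differentiable at $y$, and $\nabla\Phi(y,y')=(\nabla\Phi_k(y),0)$. By \eqref{wall}, applied at the level $A+1$, we have $|\nabla\Phi_k|\le C/\ell_k$ on $\{\Phi_k\le A+1\}$. Therefore this set contains the ball of radius $c\ell_k$ around every point of $\{\Phi_k\le A\}$.

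Given $x\in K_A$ and a choice of sign, we can thus find $x'\in K_{A+1}$ with $x_j'=x_j$ for $j<k$ and $x_k'=x_k\pm c\ell_k$. By \eqref{growth}, $|x_j'-x_j|\le C\ell_j$ for all $j$. Convexity gives $\nabla\Phi(x)\cdot(x'-x)\le A+1$, so that
\[
c\,\ell_k|\partial_k\Phi(x)|\le A+1+C\sum_{j>k}\ell_j|\partial_j\Phi(x)| .
\]
Downward induction on $k$ gives the first assertion of the following lemma. The second follows from the first, applied at the level $A+1$.

\begin{lem}\label{grad}
For every $x\in K_A$,
\[
|\partial_j\Phi(x)|\le C/\ell_j\quad(1\le j\le n),\qquad\text{and}\qquad x+c\,\cE\subset K_{A+1}.
\]
\end{lem}

\subsection{The second-order score}

Fix $x\in K_A$ and $v\in\R^n$. We apply \eqref{comm} to the log-concave functions
\[
\phi_i(y)=\big(1+e^{-y_i/\ell_i}\big)^{-1},\qquad i=1,\dots,n .
\]
By \eqref{tight} and \eqref{growth}, a process started in $K_{A+1}$ satisfies $|X_t|_Q\le C$ with probability at least $1/2$, whatever $t$ is. Therefore
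\begin{equation}\label{low}
c\le P_t\phi_i\le1,\qquad P_t(\partial_i\phi_i)\ge c/\ell_i\qquad\text{on }K_{A+1},
\end{equation}
with constants independent of $t$.

The function $uP_t\phi_i=e^{\lambda t}T_t(u\phi_i)$ is log-concave. Hence $G=\Phi-\log P_t\phi_i$ is convex. By \eqref{low} and Lemma \ref{grad}, $0\le G\le C$ on $x+c\cE$, and so $|\partial_jG(x)|\le C/\ell_j$. The same bound holds for $\partial_j\Phi(x)$. It follows that
\begin{equation}\label{aniso}
|\partial_jP_t\phi_i(x)|\le C/\ell_j\qquad\text{for all }i,j\text{ and all }t>0.
\end{equation}

Put $a_j=|v_j|/\ell_j$, and choose $t=\tau\ell_i^2$, with $\tau>0$ to be fixed. We estimate $\partial_jP_t\phi_i$ by \eqref{aniso} when $j<i$. When $j\ge i$ we use \eqref{refl} and $\ell_j\le\ell_i$. This gives
\[
|\partial_vP_t\phi_i(x)|\le C\sum_{j<i}a_j+\tau^{-1/2}\sum_{j\ge i}a_j .
\]
By \eqref{low}, $|P_t(\partial_v\phi_i)(x)|\ge c\,a_i$. Since $\|\nabla\phi_i\|_\infty\le1/\ell_i$, inequality \eqref{comm} yields
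\[
a_i\le C\sum_{j<i}a_j+C\Big(\tau^{-1/2}\sum_{j=1}^na_j+\sqrt{\tau\,v\cdot\cH(x)v}\Big),
\]
where $C$ does not depend on $\tau$. By induction on $i$,
\[
\sum_{j=1}^na_j\le C_1\Big(\tau^{-1/2}\sum_{j=1}^na_j+\sqrt{\tau\,v\cdot\cH(x)v}\Big),
\]
with $C_1=C_1(n,A)$. Taking $\tau=4C_1^2$, we obtain $|v|_Q^2\le C\,v\cdot\cH(x)v$.

The opposite inequality holds on average. By Lemma \ref{grad}, the integral of $\cH_{jj}$ over any chord of $K_A$ parallel to $e_j$ is at most $C/\ell_j$. By \eqref{nest} and \eqref{growth}, the projection of $K_A$ along $e_j$ has measure at most $C|K_A|/\ell_j$. Thus the mean of $\cH_{jj}$ over $K_A$ is at most $C/\ell_j^2$. A positive semi-definite matrix is at most $n$ times its diagonal part, and we arrive at the following result.

\begin{thm}\label{main}
Let $n\ge2$ and $A>0$. There is a constant $C=C(n,A)$ such that, for the ground state of every bounded convex domain in $\R^n$,
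\[
\frac1{C|K_A|}\int_{K_A}\cH(y)\,dy\ \le\ Q\ \le\ C\,\cH(x)\qquad\text{for all }x\in K_A .
\]
\end{thm}

Markov's inequality, applied to $\tr(Q^{-1}\cH)$, shows that \eqref{conj} can only fail for a small set of points $x$.

\begin{cor}\label{most}
For every $0<\varepsilon<1$ there is a set $K'\subset K_A$ with $|K'|\ge(1-\varepsilon)|K_A|$ such that
\[
\cH(x)\le\frac{C(n,A)}{\varepsilon}\,\cH(y)\qquad\text{for all }x\in K',\ y\in K_A .
\]
\end{cor}

\section{The Harnack inequality}\label{sec3}

\subsection{The two-dimensional case}

Let $n=2$ and fix $x\in K_A$. By Lemma \ref{grad} there is $\rho=\rho(A)>0$ such that $K_{A+1}$ contains the rectangle
\[
\{y:\ |y_1-x_1|\le4\rho\ell_1,\ |y_2-x_2|\le4\rho\ell_2\}.
\]
As $\Omega$ contains a disc of radius $\ell_2$, we have $\lambda\le C/\ell_2^2$. By \eqref{hj} and Lemma \ref{grad},
\begin{equation}\label{h22}
\cH_{22}(x)\le\tr\cH(x)\le C/\ell_2^2 .
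\end{equation}
It remains to estimate $\cH_{11}(x)$.

Let $h(s)$ be the length of the section of $\Omega$ by the line $y_1=s$. Since $h$ is concave, $\omega=\pi^2/h^2$ is convex. Integrating over this section, define
\[
p(s)=\int u^2\,dy_2,\qquad \alpha(s)=\int(\partial_1u)^2\,dy_2,\qquad \gamma(s)=\int(\partial_2u)^2\,dy_2 .
\]
The Poincar\'e inequality on an interval gives $\gamma\ge\omega p$. Testing \eqref{eig} against $u$ times a function of $y_1$, we find
\begin{equation}\label{slice}
\tfrac12p''=\alpha+\gamma-\lambda p
\end{equation}
in the sense of distributions. In particular, $p''$ is integrable.

Next, $u^2\cH_{11}=(\partial_1u)^2+u\,\partial_{22}u+\lambda u^2$. We integrate by parts over compact intervals exhausting the section. The boundary terms are eventually non-positive, because $u(s,\cdot)$ is log-concave and vanishes at both ends. Together with \eqref{slice}, this gives, for almost every $s$,
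\begin{equation}\label{slice2}
\int u^2\cH_{11}\,dy_2\le\alpha-\gamma+\lambda p\le\tfrac12p''+2(\lambda-\omega)\,p .
\end{equation}

We bound the two terms on the right. For $|s-x_1|\le4\rho\ell_1$ we have $c\ell_2\le p(s)\le C\ell_2$, the upper bound coming from \eqref{growth}. The function $p$ is log-concave. Hence, on the interval $I=\{|s-x_1|\le2\rho\ell_1\}$,
\begin{equation}\label{pp}
|p'|\le C\ell_2/\ell_1,\qquad p''\le(p')^2/p\le C\ell_2/\ell_1^2\quad\text{a.e.}
\end{equation}
By \eqref{slice}, $(\omega-\lambda)p\le\frac12p''$. Therefore $\omega\le\lambda+C/\ell_1^2$ on $I$.

A bound in the other direction follows from convexity. Let $s_0\in I$, and suppose that $m=\lambda-\omega(s_0)>0$. Choose $s_1\in I$ at distance $2\rho\ell_1$ from $s_0$, and let $s_2=(s_0+s_1)/2$. Since $\omega$ is convex, $h_0=\min\{h(s_0),h(s_2)\}$ satisfies
\[
\pi^2/h_0^2\le\lambda-m/2+C/\ell_1^2 .
\]
In the closed sections at $s_0$ and $s_2$, choose segments of length $h_0$ that meet the horizontal line through $x$. They span a parallelogram in $\overline\Omega$, whose other two sides have a slope $\beta$ with $|\beta|\le h_0/(\rho\ell_1)$. A sheared product of two sines, used as a test function, shows that
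\[
\lambda\le\frac{\pi^2}{\rho^2\ell_1^2}+(1+\beta^2)\frac{\pi^2}{h_0^2}\le\lambda-\frac m2+\frac C{\ell_1^2}.
\]
Thus $\lambda-\omega\le C/\ell_1^2$ on $I$.

By \eqref{slice2} and \eqref{pp}, the integral of $u^2\cH_{11}$ over almost every section above $I$ is at most $C\ell_2/\ell_1^2$. On the disc with centre $x$ and radius $\rho\ell_2$ we have $u\ge c$, so the mean of $\cH_{11}$ over this disc is at most $C/\ell_1^2$. Finally, \eqref{ric} gives
\[
\cL\cH_{11}=2|\cH e_1|^2\ge0,
\]
and $|\nabla\Phi|\le C/\ell_2$ on the disc. The local maximum principle \cite[Theorem 9.20]{GT} yields $\cH_{11}(x)\le C/\ell_1^2$. Combining this with \eqref{h22} and Theorem \ref{main}, we obtain

\begin{thm}\label{plane}
Let $A>0$. There is a constant $C=C(A)$ such that, for the ground state of every bounded convex planar domain,
\[
C^{-1}Q\le\cH(x)\le C\,Q\qquad\text{for all }x\in K_A .
\]
In particular, \eqref{conj} holds for $n=2$.
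\end{thm}

\subsection{The high-dimensional case}\label{sec32}

By \eqref{ric}, the curvature of a convex potential acts as a source for $\cH$. A source of small volume has little effect on the level sets. If there are enough transversal dimensions, however, its local effect on $\cH$ can be large. We first construct a potential of this kind, and then realize it by the thickness of a thin convex domain.

Let $n\ge6$ and $d=n-2$. Points of $\R\times\R^d$ are written $w=(s,y)$, and $e=(1,0)$. For a small $\delta>0$, set
\[
N=\delta^{-(d+1)/2},\qquad D=(-N,N)\times\{|y|<1\},
\]
and
\[
V(s,y)=\max\{|y|,\ \delta+q(s)\},\qquad q(s)=\frac\delta N\sqrt{\delta^2+s^2}.
\]
The potential $V$ is convex and Lipschitz. Since $q\le2\delta$ on $(-N,N)$,
\begin{equation}\label{pert}
0\le V-|y|\le3\delta\,\mathbf 1_{\{|y|\le3\delta\}}\qquad\text{on }D .
\end{equation}
Let $\psi=e^{-\Psi}$ be the Dirichlet ground state of $-\Delta+V$ on $D$, with eigenvalue $\Lambda$. The function $\Psi$ is convex, and it is even in $s$ and in $y$ separately. We normalize it by $\Psi(0)=\min\Psi=0$. The constants $c,C$ below do not depend on $\delta$.

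We first show that the level sets of $\Psi$ are long. Let $\mu$ and $\varphi$ be the first Dirichlet eigenvalue and eigenfunction of $-\Delta+|y|$ on the unit ball of $\R^d$. The function $\varphi$ is bounded and does not depend on $\delta$. Using $\cos(\pi s/2N)\,\varphi(y)$ as a test function, and \eqref{pert}, we get
\[
\Lambda\le\mu+\frac{\pi^2}{4N^2}+C\delta^{d+1}\le\mu+\frac C{N^2}.
\]
Since $V\ge|y|$, it follows that
\begin{equation}\label{kin}
\int_D(\partial_s\psi)^2\le(\Lambda-\mu)\int_D\psi^2\le\frac C{N^2}\int_D\psi^2 .
\end{equation}
Let $r>0$ be defined by $\Psi(re)=A/2$, and let $G=\{\Psi\le A/2\}$. By convexity and the symmetry in $y$, we have $|s|\le r$ on $G$. Moreover, $\{\Psi\le tA/2\}\subset tG$ for $t\ge1$. Hence
\[
\int_Ds^2\psi^2\le Cr^2|G|\le Cr^2\int_D\psi^2 .
\]
The uncertainty inequality $(\int\psi^2)^2\le4\int s^2\psi^2\int(\partial_s\psi)^2$ and \eqref{kin} now give
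\begin{equation}\label{long}
r\ge cN .
\end{equation}

Next we show that $\Psi$ is strongly curved near the origin. In the ball $U=\{|w|<\delta\}$ we have $V=\delta+q(s)$. There $\Psi$ is smooth, and $q''\ge1/(3N)$. By convexity and \eqref{hj},
\[
\|\nabla^2\Psi\|\le\Delta\Psi\le|\nabla\Psi|^2+\Lambda\qquad\text{in }U .
\]
Since $\nabla\Psi(0)=0$, integration along rays gives $|\nabla\Psi(w)|\le\sqrt\Lambda\,\tan(\sqrt\Lambda\,|w|)$. As $\Lambda\le C$, we may assume that $\sqrt\Lambda\,\delta\le\pi/4$. Then
\[
0\le\nabla^2\Psi\le2\Lambda\,I_{d+1}\qquad\text{in }U .
\]
Consequently $g=\partial_{ss}\Psi\ge0$ satisfies $|\nabla^2\Psi\,e|^2\le2\Lambda g$. With $\cL=\Delta-2\nabla\Psi\cdot\nabla$, identity \eqref{ric} yields
\[
-\cL g+4\Lambda g\ge\frac1{3N}\qquad\text{in }U .
\]
We compare $g$ with
\[
b(w)=\frac{\delta^2-|w|^2}{9(d+1)N}.
\]
Using $w\cdot\nabla\Psi\ge0$ and $4\Lambda\delta^2\le d+1$, we find $-\cL b+4\Lambda b\le1/(3N)$. Since $b$ vanishes on $\partial U$ and $g\ge0$, the maximum principle gives $g\ge b$ in $U$. Integrating twice along the $s$-axis,
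\begin{equation}\label{curved}
\Psi(\delta e)\ge\int_0^\delta(\delta-s)\,b(se)\,ds=\frac{5\,\delta^4}{108\,(d+1)N}.
\end{equation}

We now pass to a convex domain, by the familiar reduction of a thin domain to a Schr\"odinger operator (cf.\ \cite{FS}). Keep $\delta$ fixed. For small $\varepsilon>0$, let
\[
h_\varepsilon=1-\frac{2\varepsilon^2}{\pi^2}V,\qquad
\Omega_\varepsilon=\{(w,z)\in D\times\R:\ |z|<\varepsilon h_\varepsilon(w)\}.
\]
This is a centrally symmetric convex domain in $\R^n$. Uniformly on $D$,
\begin{equation}\label{thin}
\frac{\pi^2}{4\varepsilon^2h_\varepsilon^2}=\frac{\pi^2}{4\varepsilon^2}+V+O(\varepsilon^2),\qquad\nabla h_\varepsilon=O(\varepsilon^2).
\end{equation}
Let $u_\varepsilon=e^{-\Phi_\varepsilon}$ be the ground state of $\Omega_\varepsilon$, with eigenvalue $\lambda_\varepsilon$. By symmetry, its maximum $1$ is attained at the origin. The test function $\psi(w)\cos(\pi z/2\varepsilon h_\varepsilon(w))$ and \eqref{thin} give
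\[
\lambda_\varepsilon\le\frac{\pi^2}{4\varepsilon^2}+\Lambda+o(1).
\]
Let $v_\varepsilon(w,\zeta)$ be the function $u_\varepsilon(w,\varepsilon\zeta)$, extended by zero to $D\times(-1,1)$ and normalized in $L^2$. Then
\[
\int|\nabla_wv_\varepsilon|^2+\varepsilon^{-2}\int(\partial_\zeta v_\varepsilon)^2=\lambda_\varepsilon .
\]
This implies $\int(\partial_\zeta v_\varepsilon)^2\le\pi^2/4+o(1)$. By the Poincar\'e inequality on each interval $|\zeta|<h_\varepsilon(w)$ and by \eqref{thin}, it also implies
\[
\int\big(|\nabla_wv_\varepsilon|^2+Vv_\varepsilon^2\big)\le\Lambda+o(1).
\]
Thus $v_\varepsilon$ is a minimizing family for the Dirichlet form of $-\Delta+V$ on $D\times(-1,1)$, whose lowest eigenvalue is $\Lambda+\pi^2/4$. By compactness, along a sequence $\varepsilon\to0$ it converges almost everywhere to a positive multiple of $\psi(w)\cos(\pi\zeta/2)$. The functions $v_\varepsilon$ are log-concave, so the convergence is locally uniform \cite[Theorem 10.8]{Roc}. In particular,
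\[
\Phi_\varepsilon(w,0)\longrightarrow\Psi(w),\qquad w\in D .
\]

Take $\delta$ so small that $\delta<r$, which is possible by \eqref{long}, and then take $\varepsilon$ small along this sequence. By \eqref{curved} and the definition of $r$, the convex function $f(s)=\Phi_\varepsilon(se,0)$ satisfies
\[
f(0)=f'(0)=0,\qquad f(\delta)\ge c\,\delta^4/N,\qquad f(r)\le A .
\]
By Taylor's formula and \eqref{long}, there are $s_1\in(0,\delta)$ and $s_2\in(0,r)$ with
\[
f''(s_1)\ge c\,\frac{\delta^2}N,\qquad f''(s_2)\le\frac{2A}{r^2}\le\frac C{N^2}.
\]
Both of the corresponding points lie in $\{\Phi_\varepsilon\le A\}$, and
\begin{equation}\label{ratio}
\frac{f''(s_1)}{f''(s_2)}\ge c\,\delta^2N=c\,\delta^{-(n-5)/2}.
\end{equation}
The right-hand side tends to infinity as $\delta\to0$. This establishes

\begin{thm}\label{counter}
Let $n\ge6$ and $A,M>0$. There exist a centrally symmetric bounded convex domain in $\R^n$ and points $x,y\in K_A$ such that its ground state satisfies
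\[
\partial_{11}\Phi(x)>M\,\partial_{11}\Phi(y).
\]
In particular, \eqref{conj} is false for every $n\ge6$.
\end{thm}

\begin{rem}
The failure is visible in the level sets near the maximum. Theorem \ref{main} gives $K_B\subset C\sqrt B\,\cE$ for $B\le A$ in every dimension. In the plane, Theorem \ref{plane} and Lemma \ref{grad} also give $c\sqrt B\,\cE\subset K_B$. In the example above, the point $(\delta e,0)$ belongs to $C(\delta/N)\cE$, while $\Phi_\varepsilon(\delta e,0)\ge c\,\delta^4/N$ is much larger than $\delta^2/N^2$. So the second inclusion fails for $n\ge6$.
\end{rem}

\section{Conclusions}

Following the second-order score of a ground state along the heat semigroup separates Jerison's conjecture into two parts. The lower bound is true in all dimensions, and the upper bound is true on average. The pointwise upper bound holds in the plane and fails from dimension six on. The exponent in \eqref{ratio} vanishes at $n=5$, so our construction gives no information in dimensions three, four and five, where \eqref{conj} remains open. It would also be interesting to know how the best constant in Theorem \ref{main} depends on the dimension.

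\end{document}
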